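\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
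\newcommand{\cO}{\mathcal{O}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\bP}{\boldsymbol{P}}

\begin{document}

\title{$F$-purity versus log canonicity for plane curves and beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that log canonicity equals dense $F$-purity for every polynomial in two variables. For rational coefficients, the $F$-pure and log canonical thresholds agree at a set of primes of positive lower density. More generally, every two-dimensional log canonical pair is of dense $F$-pure type. In any number of variables, we prove a common extension of Hern\'andez's theorems on unique maximal points and on very general polynomials. The arithmetic input is a non-vanishing theorem for single matrix coefficients of the Cartier operator of an abelian variety over a number field, which we obtain by a transcendence argument.
\end{abstract}

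\maketitle

\section*{Introduction}

Let $f$ be a non-zero polynomial in $x_1,\dots,x_m$ that lies in $\m=(x_1,\dots,x_m)$. In characteristic $p>0$, the singularity of $f$ at the origin is measured by the \emph{$F$-pure threshold}
\[ \fpt(f)=\lim_{e\to\infty}p^{-e}\max\{r: f^r\notin \m^{[p^e]}\},\qquad \m^{[p^e]}=(x_1^{p^e},\dots,x_m^{p^e}). \]
Over $\C$ it is measured by the \emph{log canonical threshold} $\lct(f)$, the largest $c$ such that $(\mathbb{A}^m,c\dv f)$ is log canonical near the origin. If $f$ has rational coefficients, then $\fpt(f_p)\le\lct(f)$ for $p\gg0$, and equality is conjectured for infinitely many $p$ \cite[Conjecture 3.6]{MTW}. For complex coefficients one asks for equality at a dense set of reductions. When this holds we say, following \cite{Her}, that \emph{log canonicity equals dense $F$-purity for $f$}.

\begin{Example}\label{binary}
Let $f\in\Q[x_1,x_2]$ be a squarefree form of degree $d\ge3$, so that $\lct(f)=2/d$. For large $p\equiv1\bmod d$, we have $\fpt(f_p)=2/d$ exactly when $(x_1x_2)^{p-1}$ occurs in $f_p^{2(p-1)/d}$. Equivalently, the Cartier operator does not kill the form $dt/z^2$ on the curve $z^d=f_p(t,1)$. For $d=4$ this is the ordinarity of an elliptic curve. For large $d$ it concerns one eigenspace in a Jacobian of large dimension.
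\end{Example}

Hern\'andez proved the conjecture when the splitting polytope of $f$ has a unique maximal point, and when the coefficients of $f$ are algebraically independent \cite[Theorems 5.15 and 5.16]{Her}. Neither result covers Example \ref{binary}, whose thresholds were later studied in \cite{HT}. Svoray recently proved the conjecture for analytically irreducible plane curves with integer coefficients \cite{Svo}. Log canonical surfaces without boundary are of dense $F$-pure type \cite{MeS,Har}, and Fujino and Takagi \cite{FT} extended this to isolated log canonical singularities whose minimal strata have dimension at most two. The general case would follow from the weak ordinarity conjecture \cite{MS,Tak}. However, existence theorems for ordinary primes, such as those in \cite{Ogu,Fit,WZ}, need small dimension or special endomorphisms, and do not reach the Jacobians of Example \ref{binary} in general.

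Our results are the following.

\begin{enumerate}
\item \emph{Log canonicity equals dense $F$-purity for every polynomial in two variables}, and likewise for every ideal (Theorem \ref{plane}). If the coefficients are rational, then the two thresholds agree for a set of primes of positive lower density.
\item Every two-dimensional log canonical pair is of dense $F$-pure type. In any dimension, the same holds for a pair with a one-dimensional log canonical stratum over the given point (Theorem \ref{pairs} and Corollary \ref{surfaces}).
\item Theorem \ref{polytope} contains both theorems of Hern\'andez quoted above, in any number of variables. It allows the maximal points to vary along a collinear set of monomials with arbitrary non-degenerate coefficients.
\item Let $G$ be a $g$-dimensional abelian variety over a number field, $\omega$ a regular $1$-form and $v$ a tangent vector with $\omega(v)\ne0$. Then the matrix coefficient $(\Car\omega)(v)$ of the Cartier operator is non-zero above a set of primes of lower logarithmic density at least $1/(2g)$ (Theorem \ref{main}). This constant is optimal.
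\end{enumerate}

The first three statements are deduced from the fourth. The passage from a singularity to a stratum of its resolution is in the spirit of \cite{FT,Sch}. It leads to the question whether a non-zero $1$-form on a curve can become exact modulo almost all primes \emph{with $p\equiv1\bmod N$}. Without the congruence, the answer is negative by the algebraicity theorems of the Chudnovskys and Andr\'e \cite{CC,And}. These were extended to foliations by Bost \cite{Bos}, and Herblot \cite{Herb} allowed the $p$-curvature to vanish only for a proportion of the primes. Our difficulty is that the hypothesis concerns only a small proportion of the primes, and only one matrix coefficient.

We follow the Chudnovskys in playing the denominators of an abelian logarithm against the growth of theta functions. The additional step is to single out the direction $v$, much as one does in Baker's method \cite{Bak}. A weighted zero estimate produces a Taylor coefficient of the auxiliary function that involves almost only this direction. Its denominator is then governed by $(\Car\omega)(v)$ alone.

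We do not prove the conjecture for all polynomials in three or more variables. That statement includes the non-vanishing of the Hasse invariant of every Calabi--Yau hypersurface at infinitely many primes. Remark \ref{limits} describes where our method stops.

\section{Reduction to positive characteristic and the Cartier operator}

\subsection{On reduction}
Any finite collection of complex varieties, maps, divisors and forms has a model over a finitely generated $\Z$-algebra $A\subseteq\C$. It then has a reduction over the finite field $A/\mu$ for each maximal ideal $\mu$, and we write $p$ for the characteristic of this field. All properties of reductions considered below are insensitive to extension of the finite field.

\begin{Definition}
Such a property \emph{holds densely} if the maximal ideals at which it holds are dense in $\Spec A$. If the data are defined over a number field $K$, it \emph{holds with positive density} if the primes $p$ such that it holds at some $\p\mid p$ have positive lower density among all primes.
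\end{Definition}

The first notion does not depend on the model. Indeed, two models agree over a larger algebra $A'$, the map $\Spec A'\to\Spec A$ preserves closed points, and the image of each non-empty open set contains a non-empty open set. The second notion does not change when $K$ is enlarged. We use two facts about thresholds.

\begin{Proposition}\label{facts}\
\begin{enumerate}
\item \cite[Lemma 2.5]{Her} In characteristic $p$, let $\lambda\in[0,1]$ with $(p-1)\lambda\in\N$. Then $\fpt(f)\ge\lambda$ if and only if $f^{(p-1)\lambda}\notin\m^{[p]}$.
\item \cite{HY,MTW} If $\mathfrak a\subseteq\m$ is a non-zero ideal of $\C[x_1,\dots,x_m]$, then $\fpt(\mathfrak a_\mu)\le\lct(\mathfrak a)$ for all maximal ideals $\mu$ in a dense open subset of $\Spec A$.
\end{enumerate}
\end{Proposition}

\subsection{On the Cartier operator}
On a smooth variety over a perfect field of characteristic $p$, the Cartier operator $\Car$ acts on closed rational forms; see \cite[\S7]{Kat} and \cite[\S1.3]{BK}. It is additive, satisfies $\Car(\phi^p\omega)=\phi\,\Car\omega$, preserves regularity, and commutes with pullback. On a curve with local parameter $t$,
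\begin{equation}\label{cartier}
\Car\Big(\sum_i a_it^i\,\frac{dt}{t}\Big)=\sum_i a_{ip}^{1/p}\,t^i\,\frac{dt}{t}.
\end{equation}
More generally, let $y_1,\dots,y_m$ be \'etale coordinates and $\dlog y=\bigwedge_i dy_i/y_i$. Each rational function is uniquely $\phi=\sum_\beta\phi_\beta^p\,y^\beta$ with $0\le\beta_i<p$. We set $\Tr_y(\phi)=\phi_0$. Then $\Car(\phi\dlog y)=\Tr_y(\phi)\dlog y$.

\section{A weighted zero estimate}

\begin{Notation}\label{setup}
Let $G$ be a complex abelian variety of dimension $g\geq1$, and let $\omega$ be a regular $1$-form that vanishes identically on no non-zero abelian subvariety. Fix a basis $v_1,\dots,v_g$ of $\Lie G$ with dual coordinates $z_1,\dots,z_g$. Then $\exp^*\omega=d\ell$ for a linear form $\ell(z)$.

Embed $G$ in projective space by a very ample class $L$, so that $0$ is the origin of a standard affine chart. Choose affine coordinates $x_1,\dots,x_g$ of this chart that are algebraically independent on $G$. For a polynomial $P(Y,X_1,\dots,X_g)$, put
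\[F_P(z)=P\big(\ell(z),x_1(\exp z),\dots,x_g(\exp z)\big).\]
For $\beta\in\N^g$, let $|\beta|$ be the coordinate sum. Given an integer $w\ge1$, set $\wt\beta=\beta_1+w(\beta_2+\dots+\beta_g)$. The least weight of a monomial in a power series $F$ is denoted $\ord_wF$.
\end{Notation}

The next proof follows the pattern of Philippon's zero estimate \cite{Phi} and Faltings' product theorem \cite{Fal}. We give it in full because the dependence on $w$ is essential.

\begin{Proposition}\label{zero}
There is a constant $c_0$ with the following property. If $1\le w\le k\le D$ are integers, and $P\ne0$ has degree less than $k$ in $Y$ and less than $D$ in each $X_i$, then
\[\ord_wF_P\le c_0\,w^{1-1/g}k^{1/g}D.\]
\end{Proposition}

\begin{proof}
Implied constants will be independent of $w,k,D$ and $P$. Let $Z=\mathbb P^1\times G$, with affine coordinate $Y$ on the first factor, and let $o=(0,0)$. The vector fields $\partial_j=\ell(v_j)\,\partial/\partial Y+v_j$ commute, and at each point of $\mathbb A^1\times G$ they span the kernel of $\theta=dY-\omega$. We regard $P$ as a non-zero regular function near $o$. The numbers $\partial^\beta P(o)$ are the derivatives of $F_P$ at $0$.

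\emph{Step 1: degrees of derivatives.} Near $(0,0)\in G\times G$, write $x_i(q+q')=A_i(q,q')/A_0(q,q')$, where the $A_i$ are polynomials in the affine coordinates and $A_0(0,0)\ne0$. Let $U$ be the affine neighborhood of $o$ on which $Y$ is finite, $q$ is in the chart, and $A_0(q,0)\ne0$. In $\cO(U)[[z]]$ we have
\[A_0(q,\exp z)^{gD}\,P\big(Y+\ell(z),x(q+\exp z)\big)=\sum_\beta Q_\beta(Y,q)\,z^\beta .\]
Each $Q_\beta$ is a polynomial of degree at most $k$ in $Y$ and at most $cD$ in the affine coordinates of $q$, for a constant $c\in\N$. It is therefore a section of the class $M=kH+cDL$, where $H$ is the class of a fiber of $Z\to\mathbb P^1$. The first factor on the left is a unit, and the second is $\sum_\beta\partial^\beta P\cdot z^\beta/\beta!$. Hence, for any bound on $\wt\beta$, the $Q_\beta$ and the $\partial^\beta P$ generate the same ideal of $\cO(U)$.

\emph{Step 2: a common component.} Let $\sigma$ be a positive integer with $(g+1)\sigma<\ord_wF_P$. It suffices to show that $\sigma\ll w^{1-1/g}k^{1/g}D$. For $0\le j\le g+1$, let $I_j$ be generated by the $\partial^\beta P$ with $\wt\beta\le j\sigma$. The zero sets of these $g+2$ ideals decrease, contain $o$, and have dimension at most $g$. Two consecutive ones therefore have the same dimension at $o$. So for some $j$, the zero sets of $I_j$ and $I_{j+1}$ share an irreducible component through $o$.

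Let $V$ be the closure of this component in $Z$, and $r$ its codimension. Let $(\cO,\mathfrak n)$ be the local ring of $Z$ along $V$, and let $\lambda$ be the length of $\cO/I_j\cO$. By the Leibniz rule, $\partial^\beta(I_j\cO)\subseteq\mathfrak n$ whenever $\wt\beta\le\sigma$.

\emph{Step 3: two bounds for $\lambda$.} Suppose that the $\partial_i$ with $i\in J$ are independent in the normal space to $V$ at its generic point. We claim that
\begin{equation}\label{lower}
\lambda\ge\#\{\beta\in\N^J:\wt\beta\le\sigma\}.
\end{equation}
Choose $y_i\in\mathfrak n$ with $\partial_iy_{i'}\equiv\delta_{ii'}\bmod\mathfrak n$ for $i,i'\in J$. List the set in \eqref{lower} as $\beta^1,\beta^2,\dots$ in order of non-decreasing $|\beta|$. The sets $\mathfrak b_s=\{\phi\in\cO:\partial^{\beta^i}\phi\in\mathfrak n\text{ for }i\le s\}$ are ideals, by the Leibniz rule, and they contain $I_j$. Moreover $y^{\beta^s}\in\mathfrak b_{s-1}\setminus\mathfrak b_s$. This proves the claim.

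On the other hand, for nef classes $N_1,\dots,N_{g+1-r}$ on $Z$,
\begin{equation}\label{upper}
\lambda\cdot(V\cdot N_1\cdots N_{g+1-r})\le M^r\cdot N_1\cdots N_{g+1-r}.
\end{equation}
Indeed, $r$ general linear combinations of the generators $Q_\beta$ of $I_j$ form a regular sequence in $\cO$. Intersect their divisors successively, discarding at each stage the components that do not contain $V$. Discarding cannot increase degrees with respect to nef classes, and $M$ is nef. The final cycle is $eV$, where $e\ge\lambda$ is the colength of the regular sequence.

\emph{Step 4: conclusion.} If $V=\{o\}$, take $J=\{1,\dots,g\}$. Then \eqref{lower} and \eqref{upper} give
\[(\sigma/g)^g\,w^{1-g}\le M^{g+1}\ll kD^g,\]
which is the required bound.

Suppose that $\dim V>0$. We claim that $\theta|_V\ne0$. Otherwise $dY$ is holomorphic on a resolution of $V$, so $Y$ is constant on $V$. Then $V=\{0\}\times V'$, where $0\in V'$ and $\omega|_{V'}=0$. The sums $V'+\dots+V'$ stabilize to a non-zero abelian subvariety. Since $\omega$ is invariant, it vanishes on that subvariety, contrary to our assumption.

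As $\theta|_V\neq0$, the $\partial_i$ span the generic normal space of $V$, so \eqref{lower} gives $\lambda\ge(\sigma/gw)^r$. If $V$ is generically finite over its image in $G$, take every $N_i=L$ in \eqref{upper} to get $\lambda\ll kD^{r-1}$. Otherwise $V=\mathbb P^1\times V'$; take $N_1=H$ and the other $N_i=L$ to get $\lambda\ll D^r$. Since $w\le k\le D$, both cases give $\sigma\ll wD\le w^{1-1/g}k^{1/g}D$.
\end{proof}

\section{Denominators of abelian logarithms}

\begin{Notation}\label{arith}
Suppose now that the data of Notation \ref{setup} are defined over a number field $K$, and fix $w$. The completed local ring of $G$ at $0$ is $K[[z]]$, and the $dz_j$ are the expansions of regular $1$-forms $\omega_j$. Let $S$ be the set of primes $p$ such that $(\Car\omega_\p)(v_1)\ne0$ for some prime $\p\mid p$ of good reduction. For any set of primes $S'$, put
\[\Sigma_{S'}(X,k)=\sum_{p\in S',\ X/k<p\le X}\frac{\log p}{p}.\]
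By Mertens' theorem, $\Sigma_{S'}(X,k)\le\log k+O(1)$ with an absolute constant.
\end{Notation}

Choose $t_j'\in\cO_{G,0}$ with $t_j'\equiv z_j\bmod(z)^{w+1}$. Elements of $\cO_{G,0}$ are algebraic power series in $t'$. By Eisenstein's theorem, there is thus an integer $\nu\geq1$ such that the parameters $t_j=t_j'/\nu$ have the following property: the $x_i$, and the coefficients of $\omega,\omega_1,\dots,\omega_g$ with respect to the $dt_j$, lie in $\cO_K[[t]]$. We have
\begin{equation}\label{coords}
z_j\equiv\nu t_j\bmod(t)^{w+1}.
\end{equation}
Write $\ell=\sum_{\gamma\ne0}c_\gamma t^\gamma$. Since $d\ell=\omega$, we have $\gamma_jc_\gamma\in\cO_K$ for all $j$. So the denominator of $c_\gamma$ divides $\gcd(\gamma_1,\dots,\gamma_g)$.

\begin{Lemma}\label{saving}
For all but finitely many $p\notin S$, the numbers $c_{(ip,0,\dots,0)}$ with $1\le i\le w$ are integral at every prime above $p$.
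\end{Lemma}

\begin{proof}
Let $p\notin S$ be large and let $\p\mid p$. Then $p>w$ is unramified in $K$, and $G$ has good reduction at $\p$. The $t_j$ reduce to local parameters, compatibly with our expansions, and the $\omega_j$ reduce to a basis of the regular $1$-forms. Write $\Car\omega=\sum_jh_j\omega_j$ on the reduction. Here $h_1=(\Car\omega)(v_1)=0$.

Restrict to the curve $t_2=\dots=t_g=0$. By \eqref{coords}, the forms $\omega_2,\dots,\omega_g$ vanish on it to order at least $w$ at the origin, and hence so does $\Car\omega$. By \eqref{cartier}, the restriction of $\Car\omega$ is $\sum_{i\ge1}(ip\,c_{(ip,0,\dots,0)})^{1/p}\,t_1^{i-1}dt_1$. Thus $ip\,c_{(ip,0,\dots,0)}\equiv0\bmod\p$ for $i\le w$.
\end{proof}

\begin{Lemma}\label{denom}
Let $k\ge1$ and $\alpha=(a,b)\in\N\times\N^{g-1}$. There is an integer $d_\alpha\ge1$ that clears the denominator of the coefficient of $t^\alpha$ in $\ell^i\phi$, for all $i<k$ and $\phi\in\cO_K[[t]]$, and satisfies
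\[\log d_\alpha\le a\,\Sigma_S(a,k)+\Big(\frac aw+|b|\Big)\log k+O(|\alpha|)+k\sqrt{|\alpha|}\log(1+|\alpha|).\]
The implied constant is independent of $k$ and $\alpha$.
\end{Lemma}

\begin{proof}
We may add to $S$ the exceptional primes of Lemma \ref{saving}, as this changes $\Sigma_S$ by $O(1)$. The coefficient in question is an $\cO_K$-linear combination of products of fewer than $k$ numbers $c_\gamma$, whose indices have sum at most $\alpha$ in each coordinate. Each $c_\gamma$ has denominator at most $|\alpha|$. So the primes $p\le\sqrt{|\alpha|}$ together contribute at most the last term of the bound.

Let $p>\sqrt{|\alpha|}$. Each $pc_\gamma$ is $p$-integral, and $c_\gamma$ is $p$-integral unless $p$ divides every $\gamma_j$. A non-integral factor thus has either $\gamma_2+\dots+\gamma_g\ge p$ or $\gamma=(ip,0,\dots,0)$. In the second case, Lemma \ref{saving} gives $i>w$ unless $p\in S$. The number of non-integral factors is therefore at most
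\[\min\{k,\lfloor|b|/p\rfloor\}+\min\{k,\lfloor a/(wp)\rfloor\}+\mathbf 1_S(p)\min\{k,\lfloor a/p\rfloor\}.\]
By Chebyshev's estimate, for any set of primes $S'$ and any $X\ge0$,
\[\sum_{p\in S'}\min\{k,\lfloor X/p\rfloor\}\log p\le k\sum_{p\le X/k}\log p+X\,\Sigma_{S'}(X,k)\le X\big(\Sigma_{S'}(X,k)+O(1)\big).\]
Applying this with $X=|b|$, $a/w$ and $a$ gives the lemma.
\end{proof}

\section{Proof of the main arithmetic theorem}

\subsection{Abelian varieties}

\begin{Theorem}\label{main}
Let $G$ be an abelian variety of dimension $g$ over a number field $K$, with a regular $1$-form $\omega$ and a vector $v\in\Lie G$. Assume that $v$ is not tangent to any abelian subvariety of $G_{\overline K}$ on which $\omega$ vanishes; this holds if $\omega(v)\ne0$. Let $S$ be the set of primes $p$ such that $(\Car\omega_\p)(v)\ne0$ for some $\p\mid p$. Then $S$ has positive lower density, and
\[\liminf_{X\to\infty}\frac1{\log X}\sum_{p\in S,\ p\le X}\frac{\log p}p\ge\frac1{2g}.\]
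\end{Theorem}

\begin{proof}
Enlarge $K$ and divide $G$ by the largest abelian subvariety on which $\omega$ vanishes. The form $\omega$ descends, $v$ has non-zero image, $g$ does not increase, and $S$ changes by a finite set. We may thus use Notations \ref{setup} and \ref{arith}, with $v_1=v$.

Fix $0<\delta<1/2$, and then an integer $w\ge1/\delta$ with $2c_0w^{-1/g}\le\delta^2$. Let $k\ge w$ satisfy $\delta k^{1/g}\ge2$. For $D\ge k$, put
\[T=\lfloor\delta k^{1/g}D\rfloor,\qquad\text{so that}\qquad D\le T\quad\text{and}\quad k^{1/g}D\le2T/\delta.\]
Implied constants may depend on $\delta$ and $w$, but not on $k$ or $D$. We take $D$ so large in terms of $k$ that $k\log k\le T$ and $k\sqrt{wT}\log(1+wT)\le T$.

\emph{Step 1: the auxiliary function.} We seek a non-zero $P\in\cO_K[Y,X_1,\dots,X_g]$, of degree less than $k$ in $Y$ and less than $D$ in each $X_i$, such that $F_P$ vanishes to order at least $T$ at $0$. There are $kD^g$ unknowns. There is one equation for each $t^\alpha$ with $|\alpha|<T$, hence at most $T^g\le\delta kD^g$ equations.

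The coefficients of the equation for $\alpha$ are the coefficients of $t^\alpha$ in the series $\ell^ix_1^{m_1}\cdots x_g^{m_g}$. By Cauchy's inequality on a fixed polydisc, all their conjugates have absolute value at most $e^{O(T)}$. Multiplying by $d_\alpha$ makes them integral, and $\log d_\alpha\le2T\log k+O(T)$ by Lemma \ref{denom}.

Siegel's lemma \cite[Chapter I]{Lan} states that $r$ homogeneous linear equations over $\cO_K$ in $n>r$ unknowns, whose coefficients have all conjugates bounded by $B\geq1$, have a non-zero solution in $\cO_K$ with all conjugates bounded by $c_K(c_KnB)^{r/(n-r)}$. Here $r/(n-r)\le2\delta$. So $P$ exists, and the largest conjugate $\|P\|$ of a coefficient satisfies
\begin{equation}\label{height}
\log\|P\|\le4\delta T\log k+O(T).
\end{equation}

\emph{Step 2: a coefficient in the direction of $v$.} Proposition \ref{zero} and the choice of $w$ give $\tau:=\ord_wF_P\le\delta wT$. By \eqref{coords}, $t^\alpha$ equals $\nu^{-|\alpha|}z^\alpha$ plus terms of higher weight. So $F_P$ also has weighted order $\tau$ as a series in $t$. Choose $\alpha=(a,b)$ of weight $\tau$ such that the coefficient $\xi\in K$ of $t^\alpha$ in $F_P$ is non-zero. The coefficient of $z^\alpha$ is then $\nu^{-|\alpha|}\xi$. We have $a+w|b|\le\delta wT$ and $a+|b|\ge T$, whence
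\begin{equation}\label{shape}
T/2\le a\le|\alpha|\le wT\qquad\text{and}\qquad|b|\le\delta T\le2\delta a.
\end{equation}

\emph{Step 3: this coefficient is small.} Fix any embedding $K\to\C$. The projective embedding of $G$ is given by theta functions. Thus $x_i(\exp z)=\vartheta_i(z)/\vartheta_0(z)$, where the $\vartheta_i$ are entire, $\vartheta_0(0)=1$, and $|\vartheta_i(z)|\le e^{O(1+\|z\|^2)}$. The function $\vartheta_0^{gD}F_P$ is entire. Since $\alpha$ has minimal weight, its coefficient of $z^\alpha$ is again $\nu^{-|\alpha|}\xi$.

Apply Cauchy's inequality on the polydisc of radius $R=k^{1/(2g)}$. We have $DR^2=O(T)$ and $k\log R=O(T)$, so \eqref{height} and \eqref{shape} give
\[\log|\xi|\le-a\log R+\log\|P\|+O(T)\le-a\Big(\frac1{2g}-8\delta\Big)\log k+O(a).\]

\emph{Step 4: its denominator is large.} By Lemma \ref{denom} and \eqref{shape}, $d_\alpha\xi$ is a non-zero algebraic integer, and
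\[\log d_\alpha\le a\,\Sigma_S(a,k)+3\delta a\log k+O(a).\]
Some conjugate of $d_\alpha\xi$ has absolute value at least $1$. Comparing with Step 3, we find
\[\Sigma_S(a,k)\ge\Big(\frac1{2g}-11\delta\Big)\log k-O(1).\]
Given $X$ large in terms of $k$, choose $D$ with $X\le T\le2X$. Then $1/2\le a/X\le2w$, so $\Sigma_S(X,k)=\Sigma_S(a,k)+O(1)$ by Mertens' theorem. As the implied constants do not depend on $k$, we can fix $k$ so large that
\begin{equation}\label{window}
\Sigma_S(X,k)\ge\Big(\frac1{2g}-12\delta\Big)\log k\qquad\text{for all sufficiently large }X.
\end{equation}
Summing \eqref{window} over $X,X/k,X/k^2,\dots$ and letting $\delta\to0$ proves the inequality in the theorem. Finally, each term of $\Sigma_S(X,k)$ is at most $k(\log X)/X$. So \eqref{window}, for one $\delta<1/(24g)$, shows that $S$ has positive lower density.
\end{proof}

\begin{Remark}
The constant $1/(2g)$ is optimal. Let $G$ have complex multiplication by the integers of a Galois CM field $E$ of degree $2g$. Take $\omega$ and $v$ to be eigenvectors for the same embedding $\iota\colon E\to K$, with $\omega(v)=1$. Since $\Car$ commutes with pullback, $\iota(u)^{1/p}(\Car\omega)(v)=\iota(u)(\Car\omega)(v)$ modulo $\p$ for all $u\in\cO_E$. So every large $p\in S$ splits completely in $E$.
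\end{Remark}

\subsection{Differentials on curves}

\begin{Corollary}\label{curves}
Let $\eta$ be a non-zero rational $1$-form with at most simple poles on a smooth connected projective complex curve $W$, and let $N\ge1$. Then the property
\[p\equiv1\bmod N\quad\text{and}\quad\Car\eta\ne0\]
holds densely. It holds with positive density if $W$ and $\eta$ are defined over a number field.
\end{Corollary}

\begin{proof}
Suppose first that the data are defined over a number field $K$, which we enlarge as needed. If $\eta$ has a pole with residue $\rho\ne0$, then $\Car\eta$ has residue $\rho^{1/p}$ there, by \eqref{cartier}. In this case Dirichlet's theorem suffices.

Otherwise $\eta$ is the pullback of a regular form $\omega$ on the Jacobian $J$ of $W$. Choose $v\in\Lie J$ with $\omega(v)=1$, and a primitive $N$th root of unity $\zeta$. On $J^N$, put
\[\widetilde\omega=\sum_{i=1}^N\zeta^{-i}\operatorname{pr}_i^*\omega\qquad\text{and}\qquad\widetilde v=(\zeta v,\zeta^2v,\dots,\zeta^Nv).\]
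Then $\widetilde\omega(\widetilde v)=N\neq0$, and modulo $\p$ we have
\[(\Car\widetilde\omega)(\widetilde v)=(\Car\omega)(v)\sum_{i=1}^N\big(\zeta/\zeta^{1/p}\big)^i.\]
For $p\nmid N$, the sum is zero unless $p\equiv1\bmod N$. So Theorem \ref{main} shows that $p\equiv1\bmod N$ and $\Car\omega\ne0$ hold together with positive density. At a prime of good reduction, pullback to $W$ is injective on regular $1$-forms and commutes with $\Car$. Hence $\Car\eta\ne0$ at these primes.

In general, choose a model over $A$ all of whose geometric fibers satisfy the hypotheses. Given $0\ne a\in A$, the Nullstellensatz provides a homomorphism $A[1/a]\to\cO_K[1/n]$ for some number field $K$ and some $n\geq1$. By the first case, the property holds for the specialized curve at some $\p\nmid n$. It then holds at the contraction of $\p$ to $A$, which is a maximal ideal not containing $a$.
\end{proof}

\section{Log canonical pairs and plane curves}

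A \emph{pair} $(X,\Delta)$ consists of a normal complex variety $X$ and an effective $\Q$-divisor $\Delta$ such that $K_X+\Delta$ is $\Q$-Cartier. For a closed point $x\in X$, consider the following property of its reductions:
\begin{equation}\label{split}
(p-1)\Delta\text{ is integral, and }\cO_{X,x}\to F_*\cO_{X,x}\big((p-1)\Delta\big)\text{ splits.}
\end{equation}
This implies that the reduction is (sharply) $F$-pure at $x$. So if \eqref{split} holds densely, the pair is of dense $F$-pure type at $x$. For $(\mathbb A^m,c\dv f)$ at the origin and $(p-1)c\in\N$, the splitting says that $f^{(p-1)c}\notin\m^{[p]}$.

\begin{Definition}\label{lccurve}
Let $m=\dim X\ge2$. We say that $(X,\Delta)$ has a \emph{log canonical curve over $x$} if, after shrinking $X$ around $x$, there exist:
\begin{enumerate}
\item a log canonical pair $(X,\Delta')$ with $\Delta'\ge\Delta$;
\item a log resolution $\pi\colon Y\to X$ of it, with $K_Y+\Delta_Y=\pi^*(K_X+\Delta')$; and
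\item components $E_1,\dots,E_{m-1}$ of $\Delta_Y$ of coefficient $1$, and an irreducible component $W$ of their intersection with $\pi(W)=\{x\}$.
\end{enumerate}
\end{Definition}

This is a local form of the condition that the coregularity be at most one; compare \cite{FMP}.

\begin{Theorem}\label{pairs}
If $(X,\Delta)$ has a log canonical curve over $x$, then for every $N\geq1$, property \eqref{split} together with $p\equiv1\bmod N$ holds densely. It holds with positive density if the data of Definition \ref{lccurve} are defined over a number field.
\end{Theorem}

\begin{proof}
We may replace $N$ by a multiple such that $N\Delta$ is integral, and then replace $\Delta$ by $\Delta'$. After enlarging $N$ again and shrinking $X$, there is a rational $N$-canonical form $s$ with divisor $-N\Delta$ on $X$. Its divisor on $Y$ is $-N\Delta_Y$.

Near a general point of $W$, choose \'etale coordinates $y_1,\dots,y_m$ such that $y_i$ defines $E_i$ for $i<m$ and $y_m$ is a unit. Then $s=\psi\,(\dlog y)^{\otimes N}$ with $\psi$ a unit. Put $\psi_W=\psi|_W$. The residue of $s$ along $W$ is $s_W=\psi_W(dy_m/y_m)^{\otimes N}$. By adjunction, its divisor is $-N(\Delta_Y-\sum E_i)|_W$. Each point of $W$ lies on at most one further component of $\Delta_Y$, which meets $W$ transversally and has coefficient at most $1$. So the poles of $s_W$ have order at most $N$.

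Let $\widetilde W$ be the smooth projective curve with function field $\C(W)(\rho)$, where $\rho^N=\psi_W$. The form $\eta=\rho\,dy_m/y_m$ on $\widetilde W$ is an $N$th root of the pullback of $s_W$. It is therefore non-zero and has at most simple poles.

Choose a model over which all of this is preserved in the fibers, and pass to a reduction with $p\equiv1\bmod N$. On the function field of $X$, define
\[\Phi(\phi)=\Tr_y\big(\psi^{(1-p)/N}\phi\big).\]
This map does not depend on the coordinates. Indeed, if $\dlog y=u\dlog y'$, then $\psi$ is replaced by $\psi u^N$, and $\Tr_{y'}(u\phi)=u\Tr_y(\phi)$ because $\Car$ is intrinsic.

Near a smooth point of $X$ with \'etale coordinates $y'$, write $s=\psi'\,(dy')^{\otimes N}$, where $dy'=\bigwedge_i dy_i'$. Then
\[\Phi(\phi)\,dy'=\Car\big((\psi')^{(1-p)/N}\phi\,dy'\big),\]
and $(\psi')^{(1-p)/N}$ has divisor $(p-1)\Delta$. So $\Phi$ maps $\cO_X((p-1)\Delta)$ into $\cO_X$ on the smooth locus, and hence everywhere by normality. In particular $h=\Phi(1)$ is regular on $X$. If $h(x)\ne0$, then $h^{-1}\Phi$ is the splitting required in \eqref{split}.

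Now restrict the expansion $\psi^{(1-p)/N}=\sum_\beta\phi_\beta^py^\beta$ to $W$. The $\phi_\beta$ are regular at the generic point of $W$, and only the terms with $\beta_1=\dots=\beta_{m-1}=0$ survive. Hence
\[\Tr_{y_m}\big(\psi_W^{(1-p)/N}\big)=(\pi^*h)|_W=h(x),\]
where the last equality holds because $\pi(W)=\{x\}$. Since $\eta=\rho^p\,\psi_W^{(1-p)/N}dy_m/y_m$, it follows that $\Car\eta=h(x)\,\eta$. Corollary \ref{curves} completes the proof.
\end{proof}

\begin{Corollary}\label{surfaces}
The conclusions of Theorem \ref{pairs} hold at every closed point $x$ of a two-dimensional log canonical pair $(X,\Delta)$, with positive density when $X$, $\Delta$ and $x$ are defined over a number field. In particular, the pair is of dense $F$-pure type at $x$.
\end{Corollary}

\begin{proof}
Take $X$ affine, and let $\pi\colon Y\to X$ be a log resolution of the pair and of the ideal $\m_x$. Write $\m_x\cO_Y=\cO_Y(-E)$ and $K_Y+B=\pi^*(K_X+\Delta)$. Let $c\ge0$ be the largest number such that all coefficients of $B+cE$ are at most $1$. Then $c$ is rational, and some component $W$ of $E$ has coefficient $1$ in $B+cE$.

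Choose an integer $n>c$ and general linear combinations $h_1,\dots,h_n$ of generators of $\m_x$. We have $\dv(\pi^*h_i)=E+H_i$, with $H_i$ a general member of a base point free system. By Bertini's theorem, $\Delta'=\Delta+\frac cn\sum_i\dv h_i$ is log canonical, and $\pi$ and $W$ satisfy Definition \ref{lccurve}. If the original data are defined over $\overline\Q$, all these choices can be made over $\overline\Q$.
\end{proof}

\begin{Theorem}\label{plane}
Let $\mathfrak a\subseteq\m$ be a non-zero ideal of $\C[x_1,x_2]$, and let $N\ge1$. The property
\[p\equiv1\bmod N\quad\text{and}\quad\fpt(\mathfrak a_\mu)=\lct(\mathfrak a)\]
holds densely. It holds with positive density if $\mathfrak a$ is defined over a number field. In particular, log canonicity equals dense $F$-purity for every non-zero $f\in\C[x_1,x_2]$ with $f(0)=0$.
\end{Theorem}

\begin{proof}
Let $c=\lct(\mathfrak a)\le2$. Let $f$ be a product of three general linear combinations of generators of $\mathfrak a$, taken with rational multipliers if the generators have algebraic coefficients. As $c/3<1$, Bertini's theorem on a log resolution of $\mathfrak a$ shows that $(\mathbb A^2,\frac c3\dv f)$ is log canonical near the origin.

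Enlarge $N$ so that $Nc/3\in\N$. By Corollary \ref{surfaces}, $p\equiv1\bmod N$ and $f_\mu^{(p-1)c/3}\notin\m^{[p]}$ hold together densely, and with positive density in the algebraic case. For these $\mu$, Proposition \ref{facts}(1) gives $\fpt(f_\mu)\ge c/3$. Since $f\in\mathfrak a^3$, we get $\fpt(\mathfrak a_\mu)\ge3\fpt(f_\mu)\ge c$. Proposition \ref{facts}(2) gives the reverse inequality on a dense open set.
\end{proof}

In the same way, Theorem \ref{pairs} and Proposition \ref{facts} show that log canonicity equals dense $F$-purity for $f\in\C[x_1,\dots,x_m]$ whenever $(\mathbb A^m,\lct(f)\dv f)$ has a log canonical curve over the origin.

\section{Splitting polytopes with many maximal points}

\begin{Notation}
Let $f=\sum_{i=1}^nu_ix^{a_i}$, with $u_i\in\C^*$ and distinct non-zero exponents $a_i\in\N^m$. Let $E$ be the matrix with columns $a_i$, and let $\preccurlyeq$ denote coordinatewise inequality. As in \cite{Her}, the \emph{splitting polytope} is $\bP=\{s\in\mathbb R^n_{\ge0}:Es\preccurlyeq(1,\dots,1)\}$. Its \emph{maximal points} are those at which $|s|$ attains its maximum $\alpha$. Put $\gamma=\min\{1,\alpha\}$. Since $\alpha$ is the log canonical threshold of the ideal generated by the $x^{a_i}$, we have $\lct(f)\le\gamma$ \cite[\S5.1]{Her}.
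\end{Notation}

\begin{Theorem}\label{polytope}
Let $I$ and $J$ be disjoint, possibly empty, subsets of $\{1,\dots,n\}$ such that:
\begin{enumerate}
\item the $a_i$ with $i\in I$ lie on a line and, if $I\neq\emptyset$, the polynomial $\sum_{i\in I}u_ix^{a_i}$ has no repeated irreducible factor other than variables;
\item the $u_j$ with $j\in J$ are algebraically independent over $\Q(u_i:i\notin J)$;
\item there is a rational maximal point $s^*$ such that every maximal point agreeing with $s^*$ on $J$ agrees with $s^*$ outside $I$.
\end{enumerate}
Then $\lct(f)=\gamma$, and log canonicity equals dense $F$-purity for $f$. If all the $u_i$ are algebraic, the two thresholds agree with positive density.
\end{Theorem}

\begin{proof}
For $i\in I$, write $a_i=b+e_id$, where $d\in\Z^m$ is primitive, $e_i\in\N$ and $\min e_i=0$. Put $h(t)=\sum_{i\in I}u_it^{e_i}$ and $e=\deg h$. If $I$ is empty, put $h=1$. Then $h(0)\ne0$, and $h$ is squarefree by (1).

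If the non-zero coordinates of $d$ all have the same sign, we may orient the line so that they are positive. Moving all the mass of $s^*$ on $I$ to the index with $e_i=0$ then gives another maximal point satisfying (3). So we may assume one of the following:
\begin{itemize}
\item[(a)] $e_is_i^*=0$ for all $i\in I$;
\item[(b)] $d$ has coordinates of both signs.
\end{itemize}
Set $\lambda=(\gamma/\alpha)s^*\in\bP$, and put $c=\sum_{i\in I}\lambda_i\le1$ and $\kappa=\sum_{i\in I}e_i\lambda_i$. Let $N$ be a common denominator of the $\lambda_i$. For $p\equiv1\bmod N$, let $\Theta_p$ be the coefficient of $t^{(p-1)\kappa}$ in $h^{(p-1)c}$. It lies in $A_0=\Z[u_i^{\pm1}:i\notin J]$.

We claim that $p\equiv1\bmod N$ and $\Theta_p\ne0$ hold together densely in $\Spec A_0$, and with positive density if the $u_i$ are algebraic. In case (a), $\Theta_p$ is a power of the unit $h(0)$, so only the congruence is at issue. It holds densely by Corollary \ref{curves}, applied to $dt/t$.

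In case (b), clearly $0\le\kappa\le ce$. The vector
\[\sum_{i\in I}\lambda_ia_i=cb+\kappa d=c(b+ed)-(ce-\kappa)d\]
has all coordinates at most $1$, and both $b$ and $b+ed$ lie in $\N^m$. A positive coordinate of $d$ thus gives $\kappa\le1$, and a negative one gives $ce-\kappa\le1$.

Consider $\eta=\rho\,dt/t$ on the smooth projective curve with function field $\C(t,\rho)$, where $\rho^N=t^{N\kappa}h^{-Nc}$. Since $0\le\kappa\le ce$, $c\le1$ and $h$ is squarefree, $\eta$ has at most simple poles. For $p\equiv1\bmod N$,
\[\eta=\rho^p\cdot t^{-(p-1)\kappa}h^{(p-1)c}\,\frac{dt}t.\]
The Laurent polynomial $t^{-(p-1)\kappa}h^{(p-1)c}$ has all its exponents in $[-(p-1),p-1]$. So \eqref{cartier} gives $\Car\eta=\Theta_p^{1/p}\eta$, and the claim follows from Corollary \ref{curves}.

By (2), $A=A_0[u_j:j\in J]$ is a polynomial ring over $A_0$. Let $\Psi_p\in A$ be the coefficient of $x^{(p-1)E\lambda}$ in $f^{(p-1)\gamma}$. It is a sum over the $k\in\N^n$ with $|k|=(p-1)\gamma$ and $Ek=(p-1)E\lambda$. For each such $k$, the vector $\frac{\alpha}{\gamma(p-1)}k$ is a maximal point. By (3), if $k$ agrees with $(p-1)\lambda$ on $J$, then it does so outside $I$. The coefficient of $\prod_{j\in J}u_j^{(p-1)\lambda_j}$ in $\Psi_p$ is therefore
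\[\frac{((p-1)\gamma)!}{((p-1)c)!\,\prod_{i\notin I}((p-1)\lambda_i)!}\cdot\prod_{i\notin I\cup J}u_i^{(p-1)\lambda_i}\cdot\Theta_p.\]
The first factor is prime to $p$ because $\gamma\le1$, and the second is a unit of $A_0$.

Let $0\ne a\in A$. By the claim, there is a maximal ideal $\mu_0$ of $A_0$, with $p\equiv1\bmod N$, modulo which the polynomials $a$ and $\Psi_p$ are both non-zero. Choose a maximal ideal $\mu$ of $A$ over $\mu_0$ that does not contain $a\Psi_p$. As $\lambda\in\bP$, the monomial $x^{(p-1)E\lambda}$ is not in $\m^{[p]}$, so $f_\mu^{(p-1)\gamma}\notin\m^{[p]}$. By Proposition \ref{facts}, the inequalities
\[\gamma\le\fpt(f_\mu)\le\lct(f)\le\gamma\]
hold for a dense set of $\mu$. If the $u_i$ are algebraic, then $J=\emptyset$ and $A=A_0$, so they hold with positive density.
\end{proof}

\begin{Example}
A unique maximal point is a vertex of $\bP$, hence rational. So $I=J=\emptyset$ recovers \cite[Theorem 5.15]{Her}, while $J=\{1,\dots,n\}$ recovers \cite[Theorem 5.16]{Her}. Theorem \ref{polytope} also applies, with $J=\emptyset$, to
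\[f=f_0(x_1,x_2)+x_3^{d_3}+\dots+x_m^{d_m}\]
for every squarefree form $f_0$ of degree $d\geq2$. If all $d+1$ monomials occur in $f_0$, the maximal points form a polytope of dimension $d-1$.
\end{Example}

\begin{Remark}\label{limits}
Theorem \ref{main} concerns expressions that are linear in the Cartier operator on $1$-forms. It does not show that two matrix coefficients are non-zero at the same prime, nor that the determinant is non-zero. So it does not produce ordinary primes of abelian varieties, and the primes in Theorem \ref{plane} depend on the chosen singular point. For a general polynomial in three or more variables, the curve $W$ of Theorem \ref{pairs} must be replaced by a variety of higher dimension. The conjecture would then follow from the analogue of Corollary \ref{curves} for forms of top degree, which we have not been able to prove.
\end{Remark}

\end{document}
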